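\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem*{thm}{Theorem}
\newtheorem{cla}{Claim}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\hX}{\widehat X}
\newcommand{\G}{{\mathcal G}}
\newcommand{\Pa}{{\mathcal P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\phi}{\varphi}

\title{Minimal real analytic Bernoulli flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Minimal flows, Bernoulli property, real analytic dynamics.\newline
{\it Mathematics Subject Classification} 37A35, 37B05, 37C40, 37A17.}

\begin{document}
\begin{abstract} We construct a volume-preserving real analytic flow on a
closed five-dimensional manifold which is both minimal and Bernoulli.
\end{abstract}
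\maketitle

A flow or a diffeomorphism of a compact manifold is called minimal if all
its orbits are dense. A measure-preserving transformation is called
Bernoulli if it is isomorphic to the shift on a sequence of independent
identically distributed random variables. A flow $\phi^\sigma$ is Bernoulli
if $\phi^1$ is; by Ornstein's theory \cite{O}, all the maps $\phi^\sigma$,
$\sigma\ne0$, are then Bernoulli.

On a Cantor set the two properties are compatible: every Bernoulli shift
has a minimal model there \cite{J}. In smooth dynamics, randomness tends to
produce closed invariant subsets. Katok \cite{K} proved that a $C^2$
diffeomorphism with an invariant measure without zero Lyapunov exponents has
periodic points. In particular, a minimal $C^2$ diffeomorphism of a surface
has zero entropy.

Herman asked whether a diffeomorphism of positive entropy can be minimal
(see \cite[p.~141]{K}), and then constructed a real analytic example on a
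four-dimensional manifold \cite{H}. Rees \cite{Re} found a minimal
homeomorphism of the two-torus with positive entropy, and her method was
developed in \cite{BCL}. The examples of Herman and Rees are extensions of
irrational rotations, so they are not even weakly mixing. This leaves the
problem of whether a minimal real analytic system can be Bernoulli, or at
least have no non-trivial factor of zero entropy. We know of no example of
either kind in the literature.

In this note we solve this problem.

\begin{thm} There exist a closed real analytic manifold $M$ of dimension
five and a real analytic flow $\phi^\sigma$ on $M$, preserving a real
analytic volume, such that every map $\phi^\sigma$, $\sigma\ne0$, is minimal
and Bernoulli. In particular, every Bernoulli shift of finite positive
entropy is isomorphic to a minimal volume-preserving real analytic
diffeomorphism of $M$.
\end{thm}

Our flow is a special flow over Herman's diffeomorphism. It is not uniquely
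ergodic, and we do not claim that the dimension is optimal. That a time
change can remove the zero entropy factors of a flow was shown, in the
measurable category, by Ornstein and Smorodinsky \cite{OS}. To prove the
Bernoulli property we match pieces of unstable leaves, as Ornstein and Weiss
\cite{OW} did for geodesic flows. For related estimates of horocycle
averages on abelian covers see \cite{LS}.

\begin{proof}[Proof of the Theorem]
Let $G=PSL(2,\R)$ and
$$
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
u_v=\begin{pmatrix}1&v\\0&1\end{pmatrix},\qquad
s_v=\begin{pmatrix}1&0\\v&1\end{pmatrix},
$$
so that $a_tu_va_{-t}=u_{e^tv}$ and $a_ts_va_{-t}=s_{e^{-t}v}$. Fix a closed
hyperbolic surface $S$ with fundamental group $\Gamma\subset G$, and put
$$
X=G/\Gamma,\qquad \hX=G/[\Gamma,\Gamma].
$$
The deck group $\Z^d$, $d\ge4$, of the covering $\hX\to X$ acts on the
right, $x\mapsto xh$. We fix a bounded fundamental domain $E\subset\hX$ and
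give it volume one. Distances on $X$ and $\hX$ come from a right-invariant
metric on $G$. On every metric space we write $\varrho=\min(1,\dist)$.

Take a harmonic $1$-form on $S$ whose periods are dense in $\R$. Its
primitive defines a real analytic Lipschitz function $\beta$ on $\hX$,
invariant under the left action of the rotations, such that
$$
\beta(xh)=\beta(x)+b(h),
$$
where $b:\Z^d\to\R$ is a homomorphism with dense image. Multiplying the form
by a small constant, we may assume that the function
$$
r(x)=1+\beta(a_2x)-\beta(x),\qquad x\in X,
$$
takes its values in $[1/2,3/2]$.

Let $R_\theta$ be the rotation by the angle $2\pi\theta$,
$\theta\in\T=\R/\Z$. For $\al\in\R$ define, as in \cite{H},
$$
A(\theta)=R_\theta a_2,\qquad
F(\theta,x)=(\theta+\al,A(\theta)x),\qquad(\theta,x)\in\T\times X,
$$
and write $F^n(\theta,x)=(\theta+n\al,A_n(\theta)x)$. Let $M$ be the quotient
of $\T\times X\times\R$ by the map
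$(\theta,x,y)\mapsto(F(\theta,x),y-r(x))$, and let $\phi^\sigma$ be the
translation in $y$. This is a real analytic flow on a closed manifold, and
it preserves the volume $d\theta\,dx\,dy$.

For $x\in\hX$ denote by $[\theta,x,\tau]$ the point of $M$ represented by
$(\theta,x,\tau-\beta(x))$. Since $r(x)=1+\beta(A(\theta)x)-\beta(x)$, we have
\begin{equation}
[\theta,x,\tau]=[\theta,xh,\tau+b(h)]=[\theta+\al,A(\theta)x,\tau-1].
\label{1}
\end{equation}
Given $p=[\theta,x,\tau]$, put $x_n=A_n(\theta)x$ and
$\sigma_n=n+\beta(x_n)-\tau$. Then $1/2\le\sigma_{n+1}-\sigma_n\le3/2$, and
$\phi^\sigma p$ is represented by $(\theta+n\al,x_n,\sigma-\sigma_n)$. Hence,
for any other point $p'=[\theta',x',\tau']$, with $x'_n=A_n(\theta')x'$,
\begin{equation}
\varrho(\phi^\sigma p,\phi^\sigma p')\le
C_0\bigl(|\theta-\theta'|+|\tau-\tau'|+\varrho(x_n,x_n')\bigr),
\qquad\sigma_n\le\sigma\le\sigma_{n+1},
\label{2}
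\end{equation}
where $C_0$ does not depend on $p$, $p'$, $n$.

We start with the choice of $\al$. The part of the next claim which concerns
minimality is due to Herman \cite{H}; we recall the short argument. Put
$c=\cosh1$, $c'=\sinh1$.

\begin{cla} There exists $\al$ such that $F$ is minimal and
\begin{equation}
e^{-5q}<\Bigl|\al-\frac kq\Bigr|<e^{-4q}
\label{3}
\end{equation}
for infinitely many irreducible fractions $k/q$ with odd $q$.
\end{cla}

\begin{proof} In the complex coordinates $(w,\bar w)$ on $\R^2$,
$$
A(\theta)=\begin{pmatrix}c\,\zeta&c'\zeta\\c'\zeta^{-1}&c\,\zeta^{-1}
\end{pmatrix},\qquad\zeta=e^{2\pi i\theta}.
$$
Suppose that $\al=k/q$ is irreducible, with odd $q$. The trace of
$A_q(\theta)$ is a real trigonometric polynomial of degree $q$ with leading
coefficient $c^q$. It contains only odd frequencies, and it is invariant
under $\theta\mapsto\theta+k/q$. Therefore,
\begin{equation}
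\tr A_q(\theta)=2c^q\cos2\pi q\theta\qquad(\al=k/q).
\label{4}
\end{equation}

Fix an open arc $I\subset\T$ and a non-empty open set $V\subset X$. By
compactness, the set of $\al$ for which every forward orbit of $F$ meets
$I\times V$ is open. Let us show that it is dense. For $k/q$ as above with
large $q$, there is $\theta_0\in I$ at which the trace \eqref{4} equals $2$
and has non-zero derivative. Thus $A_q(\theta_0)$ is parabolic and not the
identity. The horocycle flow on $X$ is minimal \cite{He} and mixing, so
$A_q(\theta_0)$ acts minimally on $X$. Hence, there is $J$ such that for
every $x$, one of the points $F^{jq}(\theta_0,x)$, $0\le j\le J$, lies in
$I\times V$. The same holds for all $(\al,\theta)$ close to
$(k/q,\theta_0)$. For irrational $\al$, every orbit comes arbitrarily close
to the fiber over $\theta_0$, and the density follows.

So $F$ is minimal for a residual set of $\al$. The second condition is
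clearly residual as well.
\end{proof}

We fix such an $\al$. It is irrational, and the flow $\phi^\sigma$ is
minimal. From now on, $q$ is a large denominator satisfying \eqref{3}.

The cocycle $A$ has a positive Lyapunov exponent \cite{H}. By the Oseledets
theorem there is a measurable map $B:\T\to G$, whose first column is a unit
vector in the unstable direction, such that almost everywhere
\begin{equation}
A_n(\theta)B(\theta)=B(\theta+n\al)\,a_{t_n(\theta)},\qquad n\in\Z.
\label{5}
\end{equation}
Here $t_n$ are the Birkhoff sums of a bounded measurable function $\ell$,
and $\Lambda=\int_\T\ell>0$. We need a quantitative substitute for the
continuity of $\ell$.

\begin{cla} There is a function $\ell_q$ on $\T$, with Lipschitz constant at
most $e^{3q}$, such that $\int_\T|\ell-\ell_q|\le e^{-q/5}$.
\end{cla}

\begin{proof} We use Herman's extension of the cocycle into the disc. In the
coordinate $\omega=w/\bar w$, the matrix $A(\theta)$ acts by
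\begin{equation}
\omega\mapsto z\,\frac{c\,\omega+c'}{c'\omega+c},\qquad z=e^{4\pi i\theta}.
\label{6}
\end{equation}
Let $\omega_n$ be the image of $0$ under $A_n(\theta-n\al)$. Almost
everywhere, $\omega_n$ tends to the unstable direction $\omega_\infty$, and
$\ell=2\log|c+c'\omega_\infty|$. Put $\ell_q=2\log|c+c'\omega_q|$. The
derivative of \eqref{6} in $\omega$ is at most $e^2$ in the closed unit disc.
Hence, the Lipschitz constant of $\ell_q$ is $O(e^{2q})$.

For every $|z|\le1$, the map \eqref{6} sends the closed unit disc into
itself, and its denominator does not vanish there. Thus $\omega_n$ is
holomorphic in $|z|\le1$ and vanishes at $z=0$. Moreover, $A_q(\theta-q\al)$
acts by a fractional linear map with denominator $P_1(z)\omega+P_0(z)$, where
$P_0,P_1$ are polynomials and $|P_1|<|P_0|$ for $|z|\le1$. For $|z|=1$ its
determinant has modulus one, and $|P_0|\ge\|A_q(\theta-q\al)\|/2$.

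For $n>q$, the point $\omega_n$ is the image under this map of
$\widetilde\omega(z)=\omega_{n-q}(ze^{-4\pi iq\al})$. Therefore, on the unit
circle,
$$
|\omega_n-\omega_q|\le|P_0|^{-2}|\Psi|^{-1},\qquad
\Psi=1+\widetilde\omega P_1/P_0.
$$
The function $\Psi$ is holomorphic, has positive real part, and
$\Psi(0)=1$. Hence,
$$
\int_\T|\Psi|^{-1/2}\le\sqrt2\int_\T\operatorname{Re}\Psi^{-1/2}=\sqrt2.
$$
By the Cauchy--Schwarz inequality and the bound
$|\omega_n-\omega_q|\le2$,
$$
\int_\T|\omega_n-\omega_q|\le C\int_\T|\omega_n-\omega_q|^{1/4}
\le C\Bigl(\int_\T\|A_q\|^{-1}\Bigr)^{1/2}.
$$
By \eqref{3}, replacing $\al$ by $k/q$ changes $A_q$ by $O(q^2e^{-3q})$. So
\eqref{4} gives
$$
\|A_q(\theta)\|\ge\max(1,\,c^q|\cos2\pi q\theta|-1),
$$
and $\int_\T\|A_q\|^{-1}\le Cqc^{-q}$. It remains to let $n\to\infty$ and to
note that $\log c>2/5$.
\end{proof}

Let us explain how the Bernoulli property will arise. By \eqref{5}, the
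motion in the fiber is the geodesic flow observed at the times $t_n(\theta)$.
By \eqref{2}, we must match two such motions in the cover $\hX$, where they
are diffusive. During $N$ steps the diffusion can absorb a shift of $N^{1/3}$
steps, which allows us to make two given angles $\theta$, $\theta'$ very
close. The sequences $t_n(\theta)$ and $t_n(\theta')$ still drift apart, and
we have to insert or delete a piece of geodesic many times. The main point is
that one insertion destroys the matching during only $N^{o(1)}$ steps on
average. This is much less than the $\sqrt N$ steps needed to absorb a
displacement, because an insertion changes the variance of the diffusion but
not its mean.

For finite sequences $T=(T_n)$, $T'=(T'_n)$ of equal length and probability
measures $\nu,\nu'$ on $\hX$, put
$$
W(T,\nu;T',\nu')=\inf\,\E\sum_n\varrho(a_{T_n}y,a_{T'_n}y'),
$$
where the infimum is over all pairs of random points $y,y'$ with laws
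$\nu,\nu'$. This quantity satisfies the triangle inequality and is jointly
convex in $(\nu,\nu')$. An {\it arc} of length $|I|$ is the uniform
probability measure on a set $\{u_vy:v\in I\}$, where $I$ is an interval.
Given $N$, an arc is {\it short} if its length belongs to $[1/N,2]$. Every
arc of length at least $1/N$ is an average of short arcs. Set
$\gamma=10^{-3}$.

\begin{cla} Fix $L>0$, and let $N$ be sufficiently large. Suppose that $T$
has at most $N$ terms and $T_n\ge\Lambda n/2-L$, $n\ge0$. Let $\nu,\nu'$ be
short arcs at distance at most $Q$ from each other, $Q\ge1$, and let
$\Delta\in\R$. Then
\begin{align}
W(T,\nu;T,\nu')&\le QN^{1/2+\gamma},\label{7}\\
W(T,\nu;T+\Delta,\nu)&\le(1+|\Delta|)N^\gamma.\label{8}
\end{align}
\end{cla}

\begin{proof} The constants here may depend on $L$. We call a quantity
negligible if it is $O(N^{-j})$ for every $j$, and we put
$t_*=N^{\gamma/(2d)}$. Applying a deck transformation, we may assume that
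$\nu$ meets $E$.

First we smooth the arcs. Let $y$ have law $\nu$, and let $v_1,v_2,v_3$ be
independent, with a fixed smooth compactly supported density rescaled by
$N^{-3}$. The point $s_{v_3}a_{v_2}u_{v_1}y$ has a smooth density $f$ with
support of bounded diameter, and each $C^j$ norm of $f$ is bounded by a power
of $N$. The element $u_{v_1}$ changes $\nu$ by $O(N^{-2})$ in total
variation, $a_{v_2}$ commutes with the geodesic flow, and $s_{v_3}$ is
contracted by it. Hence,
$$
W(T+\Delta,\nu;T+\Delta,f)\le C(1+|\Delta|),\qquad\Delta\in\R.
$$
Define $f'$ from $\nu'$ in the same way. The group $G$ acts on functions by
$(gf)(x)=f(g^{-1}x)$. It suffices to estimate $W(T,f;T,f')$ and
$W(T,f;T,a_\Delta f)$.

Fix a smooth probability density $\psi$ supported in $(0,1)$, and define
$$
S_t=\int\psi(v)\,s_{e^tv}\,dv=a_{-t}S_0a_t,\qquad
f_t=S_0a_tf,\qquad f'_t=S_0a_tf'.
$$
We are going to prove that for $1\le t\le2N$,
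\begin{align}
\|S_t(f-f')\|_1=\|f_t-f'_t\|_1&\le Ct_*^d\,Q\,t^{-1/2},\label{9}\\
\|S_t(f-a_\Delta f)\|_1=\|f_t-f_{t+\Delta}\|_1&\le
Ct_*^d(1+|\Delta|)\,t^{-1}.\label{10}
\end{align}
The left-hand sides are at most $2$. So we may assume that $t\ge4t_*$, that
$t\ge Q^2$ in \eqref{9}, and that $|\Delta|\le t/4$ in \eqref{10}.

For $\xi\in[-1/2,1/2]^d$ let $\mathcal H_\xi$ be the space of functions $g$
on $\hX$ such that $g(xh)=e^{2\pi i\xi\cdot h}g(x)$, with the norm of
$L^2(E)$. It is a unitary representation of $G$. The transform
$$
f^\xi(x)=\sum_{h\in\Z^d}e^{-2\pi i\xi\cdot h}f(xh)
$$
commutes with $G$, and $\|f\|_2^2=\int\|f^\xi\|^2d\xi$.

The rotation invariant vectors of $\mathcal H_\xi$ carry the twisted
Laplacian of $S$. By \cite{PS}, its lowest eigenvalue $\lambda(\xi)$ is
positive for $\xi\ne0$ and comparable to $|\xi|^2$. For $|\xi|<\xi_0$, with
$\xi_0$ small, it is simple and at most $3/16$, and the other eigenvalues are
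bounded away from zero. For these $\xi$ let $\mathcal H^0_\xi$ be the
subrepresentation generated by the lowest eigenfunction. For $|\xi|\ge\xi_0$
put $\mathcal H^0_\xi=0$.

The orthogonal complement of $\mathcal H^0_\xi$ has no invariant vectors and
has a spectral gap which is uniform in $\xi$. By \cite{Ra}, its smooth
vectors satisfy
$$
|\langle s_vg,g\rangle|\le C(1+|v|)^{-c_0}\|g\|_*^2,
$$
where $\|\cdot\|_*$ is a fixed Sobolev norm and $C,c_0>0$ do not depend on
$\xi$. Since $\|S_0a_tg\|=\|S_tg\|$, expanding the square shows that
$\|S_0a_tg\|\le Ce^{-c_1t}\|g\|_*$ with $c_1>0$. The projections commute with
$G$, so they do not increase Sobolev norms. Thus, for $t\ge t_*$, the
component of $f_t^\xi$ orthogonal to $\mathcal H^0_\xi$ is negligible.

On $\mathcal H^0_\xi$ we use a differential equation, as in \cite{Ra} and
\cite{Bu}. Let $H,U,V$ be the generators of $a_t,u_v,s_v$. The Casimir
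operator $H^2+H+VU$ equals $-\lambda(\xi)$ on this space. Also,
$Ua_t=e^{-t}a_tU$, and $S_0V=-\int\psi'(v)s_v\,dv$ is bounded. Hence, for
smooth $g\in\mathcal H^0_\xi$, the function $J(t)=S_0a_tg$ satisfies
$$
\|J''+J'+\lambda(\xi)J\|=\|S_0VUa_tg\|\le Ce^{-t}\|g\|_*.
$$
Write $\lambda(\xi)=\mu(1-\mu)$ with $\mu=\mu(\xi)\in[0,1/4]$. The
differential operator on the left is $(\partial_t+1-\mu)(\partial_t+\mu)$.
One integration gives $\|J'+\mu J\|\le Ce^{-t/2}\|g\|_*$, and a second one
shows that
\begin{equation}
\bigl\|f^\xi_t-e^{-\mu(\xi)(t-t_*)}f^\xi_{t_*}\bigr\|
\ \text{ is negligible, uniformly in $\xi$ and $t\ge t_*$.}
\label{11}
\end{equation}
For $|\xi|\ge\xi_0$ both terms are negligible, and we put $\mu(\xi)=|\xi|^2$.
So $\mu(\xi)$ is always comparable to $|\xi|^2$. The same statement holds for
$f'$.

The space $\mathcal H^0_0$ consists of the constants. Therefore
$\|f^0_{t_*}-1\|$ is negligible. The function $f_{t_*}$ is non-negative and
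is supported within distance $C(t_*+Q)$ of $E$. Hence, pointwise on $E$,
$$
|f^\xi_{t_*}|\le f^0_{t_*},\qquad
|f^\xi_{t_*}-f^0_{t_*}|\le C|\xi|(t_*+Q)f^0_{t_*},
$$
and similarly for $f'$. Combining this with \eqref{11}, we get, up to
negligible terms,
\begin{align*}
\|f^\xi_t-(f'_t)^\xi\|&\le C(t_*+Q)\,|\xi|\,e^{-\mu(\xi)t/2},\\
\|f^\xi_t-f^\xi_{t+\Delta}\|&\le C|\Delta|\,|\xi|^2e^{-\mu(\xi)t/2}.
\end{align*}
Integration of the squares in $\xi$ gives, again up to negligible terms,
\begin{equation}
\|f_t-f'_t\|_2\le C(t_*+Q)\,t^{-\frac12-\frac d4},\qquad
\|f_t-f_{t+\Delta}\|_2\le C|\Delta|\,t^{-1-\frac d4}.
\label{12}
\end{equation}

To pass to $L^1$, define $h(t,y)\in\Z^d$ by $a_ty\in E\,h(t,y)$, $y\in E$. Up
to a bounded error, its coordinates are integrals along the geodesic flow of
smooth functions with zero mean, given by harmonic forms. For an Anosov flow
with a Gibbs measure, such integrals are $O(\sqrt t)$ in every $L^j$,
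$j<\infty$ \cite{MT}. Since $f$ and $f'$ are bounded by a power of $N$,
Markov's inequality shows that the densities in \eqref{12} have negligible
mass outside the union of the sets $Eh$, $|h|\le Ct_*\sqrt t$. This union has
volume $O(t_*^dt^{d/2})$. Now \eqref{9} and \eqref{10} follow from \eqref{12}
and the Cauchy--Schwarz inequality.

Finally, we use a shift-coupling along stable horocycles (compare
\cite{AT}). Let $\widetilde f$ be $f'$ or $a_\Delta f$, and let $j_0$ be the
least integer with $2^{j_0}\ge N$. Match the common part
$\min(f,\widetilde f)$ with itself. At stage $j=0,1,\ldots,j_0$, move each
unmatched point by $s_{v\exp(2^j)}$, where $v$ has density $\psi$, and match
the common part of the two resulting densities. After stage $j$, the
unmatched densities are the positive and negative parts of
$$
S_{2^j}\cdots S_2S_1(f-\widetilde f).
$$
These operators are commuting contractions of $L^1$, so the unmatched mass is
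at most $\|S_{2^j}(f-\widetilde f)\|_1$. What remains after stage $j_0$ is
matched arbitrarily.

If two points are matched at stage $j$, then their original positions
satisfy $y'=s_vy$ with $|v|\le2\exp(2^j)$. By our assumption on $T$,
$$
\sum_n\varrho(a_{T_n}y,a_{T_n}y')\le\sum_n\min(1,C|v|e^{-T_n})\le C2^j.
$$
Therefore,
$$
W(T,f;T,\widetilde f)\le
C+C\sum_{j=0}^{j_0}2^j\|S_{2^j}(f-\widetilde f)\|_1.
$$
By \eqref{9} and \eqref{10}, the right-hand side is at most
$Ct_*^dQ\sqrt N$ in the first case, and at most $Ct_*^d(1+|\Delta|)\log N$ in
the second. Since $t_*^d=N^{\gamma/2}$, we obtain \eqref{7} and \eqref{8}.
\end{proof}

We return to the flow. Let $p=[\theta,x,\tau]$ be a random point of $M$,
with $(\theta,x,\tau)$ uniformly distributed in the fundamental domain
$$
\Omega=\{(\theta,x,\tau):\ x\in E,\ 0\le\tau-\beta(x)<r(x)\}.
$$
In particular, $\theta$ is uniform on $\T$. Put
$$
p(v)=[\theta,\,B(\theta)u_vB(\theta)^{-1}x,\,\tau].
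$$
The first column of $B(\theta)$ is a unit vector. Hence,
$B(\theta)u_vB(\theta)^{-1}$ is at distance $O(|v|)$ from the identity,
uniformly in $\theta$.

Let $p'=[\theta',x',\tau']$ be an independent copy of $p$. Put
$N=3\lceil e^{15q}\rceil$, and for small $\kappa>0$ define
$$
\mathcal W_q(p,p')=\inf\,\E\,\frac3N\sum_{0\le j<N/3}
\varrho\bigl(\phi^jp(v),\phi^jp'(v')\bigr),
$$
where the infimum is over all pairs of random variables $v,v'$, each uniform
on $[0,\kappa]$.

\begin{cla} For every small fixed $\kappa$, the mean value of
$\mathcal W_q(p,p')$ tends to zero as $q\to\infty$ along the denominators in
\eqref{3}.
\end{cla}

\begin{proof} Fix $\eps>0$. By the theorems of Birkhoff and Lusin, there are
$L>0$ and a compact set $\G\subset\T$ of measure at least $1-\eps$, such that
$B$ is continuous on $\G$ and
\begin{equation}
t_n(\theta)\ge\Lambda n/2-L,\qquad t_{-n}(\theta)\le-\Lambda n/2+L,
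\qquad\theta\in\G,\ n\ge0.
\label{13}
\end{equation}
The constants $C$ below may depend on $\eps$ and $\kappa$.

By \eqref{3}, the distance from $q\al$ to $\Z$ lies between $qe^{-5q}$ and
$qe^{-4q}$. So there is an integer $D$, $0\le D\le e^{5q}\le N^{1/3}$, such
that
$$
\theta''=\theta'+D\al\qquad\text{satisfies}\qquad
|\theta''-\theta|\le qe^{-4q}.
$$
Call $n\in[0,N)$ {\it good} if both $\theta+n\al$ and $\theta''+n\al$ belong
to $\G$. With probability at least $1-2\eps-o(1)$, we have
$\theta,\theta'\in\G$, all but $3\eps N$ indices are good, and
\begin{equation}
\sum_{0\le n<N}|\ell(\theta''+n\al)-\ell(\theta+n\al)|\le N^{1-3\gamma}.
\label{14}
\end{equation}
Indeed, the number of good indices is controlled by the ergodic theorem
along the orbits of $\theta$ and $\theta'$. Next, by Claim~2 and Markov's
inequality, with probability $1-o(1)$ the sums of $|\ell-\ell_q|$ over the
first $2N$ points of these two orbits are at most $Ne^{-q/10}$. The sum
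\eqref{14} with $\ell_q$ in place of $\ell$ is at most $Nqe^{-q}$. This gives
\eqref{14}. From now on $p,p'$ are fixed and have these properties.

The image of $b$ is dense, so there is $h\in\Z^d$, $|h|\le C(1+D)$, such that
$\tau''=\tau'-D+b(h)$ satisfies $|\tau''-\tau|\le\eps$. By \eqref{1} and
\eqref{5},
\begin{align*}
p(v)&=[\theta,B(\theta)y,\tau],&y&=u_vB(\theta)^{-1}x,\\
p'(v')&=[\theta'',B(\theta'')y',\tau''],&
y'&=a_{t_D(\theta')}u_{v'}B(\theta')^{-1}x'h.
\end{align*}
The laws $\nu$ of $y$ and $\nu'$ of $y'$ are arcs of length at least
$\kappa e^{-L}$. Both are contained in the $CN^{1/3}$-neighborhood of $E$.
Put $T_n=t_n(\theta)$ and $T'_n=t_n(\theta'')$, $0\le n<N$. Denote by $W_\G$
the quantity defined as $W$, but with the sum taken over the good indices
only. We are going to show that
\begin{equation}
W_\G(T,\nu;T',\nu')=o(N).
\label{15}
\end{equation}

Cutting $\nu'$ into short arcs, we get from \eqref{7} and \eqref{13} that
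$$
W_\G(T,\nu;T,\nu')\le CN^{5/6+\gamma}.
$$
It remains to replace $T$ by $T'$, which we do block by block. Put
$m=\lceil N^{2\gamma}\rceil$ and $n_0=0$. Let $n_{i+1}$ be the first good
index which is at least $n_i+m$, as long as it exists. There are
$O(N^{1-2\gamma})$ indices $n_i$. Let $V_i$ be the part of the sum \eqref{14}
over $n_i\le n<n_{i+1}$; the last block ends at $N$. Define
$$
T^i_n=\begin{cases}T'_n,&n\le n_i,\\
T'_{n_i}+T_n-T_{n_i},&n>n_i.\end{cases}
$$
Then $T^0=T$. Let $Z^i$ coincide with $T'$ for $n\le n_{i+1}$ and with $T^i$
for $n>n_{i+1}$. For the last block, $Z^i=T'$.

The sequences $T^i$ and $Z^i$ differ at no more than $m$ good indices, and
by at most $V_i$. Using the same point for both, we obtain
\begin{equation}
W_\G(T^i,\nu';Z^i,\nu')\le CmV_i.
\label{16}
\end{equation}

Now compare $Z^i$ and $T^{i+1}$, and write $l=n_{i+1}$. Both sequences equal
$T'_n$ for $n\le l$. For $n>l$,
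$$
T^{i+1}_n=T'_l+(T_n-T_l),\qquad Z^i_n=T^{i+1}_n+\Delta,\qquad|\Delta|\le V_i.
$$
The index $l$ is good. By \eqref{13}, $T'_l\ge-L$, so the image of $\nu'$
under $a_{T'_l}$ is an arc of length at least $1/N$. Cut it into short arcs.
On each of them apply \eqref{8} to the sequence $(T_n-T_l)_{n>l}$, which is
admissible by \eqref{13}. This couples two points of the same short arc, and
the indices $n>l$ contribute at most $(1+V_i)N^\gamma$. The two points differ
by $u_v$ with $|v|\le2$. So, by \eqref{13} again, the indices $n\le l$
contribute at most $C\sum_{n\le l}e^{T'_n-T'_l}\le C$. Thus,
\begin{equation}
W_\G(Z^i,\nu';T^{i+1},\nu')\le(1+V_i)N^\gamma+C.
\label{17}
\end{equation}
Summing \eqref{16} and \eqref{17} over $i$ and using \eqref{14}, we get
$$
W_\G(T,\nu';T',\nu')\le CN^{1-\gamma},
$$
and \eqref{15} is proved.

Couple $v$ and $v'$ according to \eqref{15}. By \eqref{5}, the points $x_n$
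and $x'_n$ which enter \eqref{2} for $p(v)$ and $p'(v')$ are
$$
x_n=B(\theta+n\al)a_{T_n}y,\qquad x'_n=B(\theta''+n\al)a_{T'_n}y'.
$$
For good $n$, the two values of $B$ are bounded and differ by $o(1)$. Hence,
$$
\E\sum_{0\le n<N}\varrho(x_n,x'_n)\le3\eps N+o(N).
$$
Every integer in $[1,N/3)$ belongs to one of the intervals
$[\sigma_n,\sigma_{n+1})$, $0\le n<N$, associated with $p(v)$. Each of these
intervals contains at most two integers. So \eqref{2} gives
$\mathcal W_q(p,p')\le24C_0\eps+o(1)$. Since $\mathcal W_q\le1$ for all
$p,p'$, and $\eps$ is arbitrary, the claim follows.
\end{proof}

Now we can prove that $\phi^1$ is Bernoulli. Let $\Pa$ be a finite partition
of $M$ with piecewise smooth boundary. The $\delta$-neighborhood of
$\partial\Pa$ has volume $O(\delta)$. For a point $p$ put
$$
p^-=\bigl(\Pa(\phi^{-j}p)\bigr)_{j\ge1},\qquad
p^+=\bigl(\Pa(\phi^jp)\bigr)_{0\le j<N/3}.
$$
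Let $\bar d$ be the Kantorovich distance between laws of finite words,
associated with the normalized Hamming distance. For a random pair $(P^-,P^+)$
define
$$
\Phi(P^-,P^+)=\E\,\bar d\bigl(\operatorname{Law}(P^+\mid P^-),
\operatorname{Law}(P^+)\bigr).
$$
The partition $\Pa$ is very weak Bernoulli if $\Phi(p^-,p^+)$ is arbitrarily
small for suitable $N$. If this holds for an increasing sequence of
partitions generating the $\sigma$-algebra, then $\phi^1$ is Bernoulli
\cite{O}, \cite{OW}. Note that if the law of $(P^-,P^+)$ is changed by $\eps$
in total variation, then $\Phi$ changes by $O(\eps)$, uniformly in $N$.

Let $v$ be uniform on $[0,\kappa]$ and independent of $p$. The map
$$
(\theta,x,\tau)\mapsto(\theta,B(\theta)u_vB(\theta)^{-1}x,\tau)
$$
preserves the measure of $\T\times\hX\times\R$ and tends to the identity as
$v\to0$. So the law of $p(v)$ tends to the normalized volume in total
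variation as $\kappa\to0$.

Next, by \eqref{2}, \eqref{5} and the ergodic theorem, for almost every $p$,
$$
\varrho(\phi^{-j}p(v),\phi^{-j}p)\le C(p)\,v\,e^{-\Lambda j/4},\qquad j\ge1.
$$
By the Borel--Cantelli lemma, $\dist(\phi^{-j}p,\partial\Pa)\ge c(p)j^{-2}$
with $c(p)>0$. Hence, $p(v)^-=p^-$ with probability tending to one as
$\kappa\to0$. Therefore,
$$
\Phi(p^-,p^+)\le\Phi(p^-,p(v)^+)+\eta(\kappa),
$$
where $\eta(\kappa)$ denotes a quantity which does not depend on $N$ and
tends to zero with $\kappa$.

By the convexity of $\bar d$, the first term on the right is at most the
mean, over $p$ and $p'$, of the $\bar d$-distance between the laws of
$p(v)^+$ and $p'(v')^+$ for fixed $p,p'$. If two points lie in different
elements of $\Pa$, then either their distance is at least $\delta$, or the
first one is within $\delta$ of $\partial\Pa$. Thus, for every small
$\delta>0$,
$$
\Phi(p^-,p^+)\le\delta^{-1}\,\E\,\mathcal W_q(p,p')+C\delta+\eta(\kappa).
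$$
We choose first $\delta$ and $\kappa$, and then $q$ by Claim~4. This makes
the right-hand side arbitrarily small. So $\Pa$ is very weak Bernoulli, and
the flow is Bernoulli.

In particular, the flow has no non-constant continuous eigenfunctions. Since
it is minimal, this implies that every map $\phi^\sigma$, $\sigma\ne0$, is
minimal. Finally, the entropy of $\phi^1$ is positive and finite, so the
entropy of $\phi^\sigma$ takes all values in $(0,\infty)$. The last assertion
of the Theorem now follows from Ornstein's isomorphism theorem \cite{O}.
\end{proof}

\begin{thebibliography}{BCL}

\bibitem[AT]{AT} D.~Aldous, H.~Thorisson, {\it Shift-coupling}, Stochastic
Process. Appl. {\bf 44} (1993), 1--14.

\bibitem[BCL]{BCL} F.~B\'eguin, S.~Crovisier, F.~Le~Roux, {\it Construction
of curious minimal uniquely ergodic homeomorphisms on manifolds: the
Denjoy--Rees technique}, Ann. Sci. \'Ecole Norm. Sup. {\bf 40} (2007),
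251--308.

\bibitem[Bu]{Bu} M.~Burger, {\it Horocycle flow on geometrically finite
surfaces}, Duke Math. J. {\bf 61} (1990), 779--803.

\bibitem[He]{He} G.~A.~Hedlund, {\it Fuchsian groups and transitive
horocycles}, Duke Math. J. {\bf 2} (1936), 530--542.

\bibitem[H]{H} M.~R.~Herman, {\it Construction d'un diff\'eomorphisme minimal
d'entropie topologique non nulle}, Ergodic Theory Dynam. Systems {\bf 1}
(1981), 65--76.

\bibitem[J]{J} R.~I.~Jewett, {\it The prevalence of uniquely ergodic
systems}, J. Math. Mech. {\bf 19} (1970), 717--729.

\bibitem[K]{K} A.~Katok, {\it Lyapunov exponents, entropy and periodic orbits
for diffeomorphisms}, Publ. Math. IH\'ES {\bf 51} (1980), 137--173.

\bibitem[LS]{LS} F.~Ledrappier, O.~Sarig, {\it Unique ergodicity for
non-uniquely ergodic horocycle flows}, Discrete Contin. Dyn. Syst. {\bf 16}
(2006), 411--433.

\bibitem[MT]{MT} I.~Melbourne, A.~T\"or\"ok, {\it Convergence of moments for
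Axiom A and non-uniformly hyperbolic flows}, Ergodic Theory Dynam. Systems
{\bf 32} (2012), 1091--1100.

\bibitem[O]{O} D.~S.~Ornstein, {\it Ergodic theory, randomness, and dynamical
systems}, Yale University Press, 1974.

\bibitem[OS]{OS} D.~S.~Ornstein, M.~Smorodinsky, {\it Ergodic flows of
positive entropy can be time changed to become $K$-flows}, Israel J. Math.
{\bf 26} (1977), 75--83.

\bibitem[OW]{OW} D.~S.~Ornstein, B.~Weiss, {\it Geodesic flows are
Bernoullian}, Israel J. Math. {\bf 14} (1973), 184--198.

\bibitem[PS]{PS} R.~Phillips, P.~Sarnak, {\it Geodesics in homology classes},
Duke Math. J. {\bf 55} (1987), 287--297.

\bibitem[Ra]{Ra} M.~Ratner, {\it The rate of mixing for geodesic and
horocycle flows}, Ergodic Theory Dynam. Systems {\bf 7} (1987), 267--288.

\bibitem[Re]{Re} M.~Rees, {\it A minimal positive entropy homeomorphism of
the $2$-torus}, J. London Math. Soc. (2) {\bf 23} (1981), 537--550.

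\end{thebibliography}

\end{document}
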